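\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{obs}[thm]{Observation}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\title{Snap Rounding in Three and Higher Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{snap rounding} moves a set of $n$ simplices onto a simplicial complex with integer vertices, so that faces stay near their original positions and may collapse but never pass through one another. In three dimensions the best known rounding has size $O(n^{13})$ and error $3/2$. We give two algorithms that work in every fixed dimension $d$. The first has size polynomial in $n$ alone; for $d=3$ it has size $O(n^7)$ and error $1$. The second has error $1/2+\epsilon$ and size $O(n^d\log^{d-1}N)$, where $N$ bounds the coordinates. This error is optimal up to $\epsilon$, and this size is optimal up to the logarithmic factor.
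\end{abstract}

\section{Introduction}

Geometric constructions increase the precision needed to store a model, so their results must eventually be rounded. The need arises in solid modeling, in mesh generation, and whenever Boolean operations are applied to the output of earlier ones. Moving each vertex to the nearest grid point is not safe, because it can push one face through another. The \emph{Snap Rounding Problem} asks for a safe alternative: given $n$ simplices in $\R^d$, subdivide them and move them continuously onto a small simplicial complex with integer vertices, so that each face stays within a constant Hausdorff distance of its original position, and points that meet never separate again.

In the plane the problem has a classical solution of size $O(n^2)$ with error $1/2$ in the $L_\infty$ metric~\cite{GM,Hobby}. A comparable solution in three dimensions has been sought since the 1990s~\cite{Fortune,GGHT,Milenkovic}. The first algorithm that rounds triangles onto a prescribed grid is due to Devillers, Lazard and Lenhart~\cite{DLL18,DLL20}. For triangles with disjoint interiors it has error $3/2$, size $O(n^{13})$ and running time $O(n^{15})$. We know of no rounding of polynomial size for $d\ge4$. This paper solves the problem in every fixed dimension, for simplices that may intersect arbitrarily, with nearly optimal error and size.

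Our starting point is an idea that Ahmed, Das, Lodha, Lubiw, Maheshwari and Roy~\cite{Ahmed} used for shortest descending paths. They obtain the Steiner points on all edges of a terrain from one common family of slices, so that rounding to Steiner points cannot reverse the order of two heights. We also derive all Steiner points from a common family of slices. Since we have to preserve the order of faces, our slices follow the faces instead of being horizontal.

Our first algorithm has error $2^{d-3}$ and size $O(n^{2^d-1})$. For $d=3$ it has error $1$, size $O(n^7)$ and running time $O(n^{10}\log n)$, which improves all three worst-case bounds of~\cite{DLL20}. Our second algorithm takes any fixed $\epsilon>0$ and an input in $[-N,N]^d$, and has error $1/2+\epsilon$ and size $O(n^d\log^{d-1}N)$. For $d=3$ this size is $O(n^3\log^2N)$. No rounding can guarantee error below $1/2$, and every rounding with constant error needs size $\Omega(n^d)$ in the worst case. Thus the second algorithm is nearly optimal in both respects, whereas the first is simpler and is unaffected by the resolution of the grid.

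Section~\ref{sec:prelim} states the problem precisely, reviews earlier work, and describes a final step that the two algorithms share. The algorithms occupy Sections~\ref{sec:first} and~\ref{sec:second}, and Section~\ref{sec:conclusion} lists what remains open.

\section{Preliminaries}\label{sec:prelim}

\subsection{Terminology}

The dimension $d\ge2$ is fixed, and constants in $O(\cdot)$ may depend on it. The input is a set $S$ of $n$ closed simplices of dimension at most $d-1$, contained in the cube $D=[-N,N]^d$, where $N\ge2$. At the cost of a constant factor in $n$, we assume that $S$ contains all faces of its members. We make no general position assumption. Running times refer to a real RAM that has the floor function and can find roots of polynomials of constant degree.

A \emph{complex} is a finite geometric simplicial complex. Its \emph{size} is its number of simplices, and $|T|$ denotes the union of the simplices of a complex $T$. The \emph{carrier} of a point of $|T|$ is the smallest simplex of $T$ containing it. A family of finite point sets, closed under taking subsets, spans a complex if and only if no point is given by two different convex combinations, each supported on a member of the family.

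The following requirements are those of~\cite{DLL20}, stated for any dimension.

\begin{defn}[Snap Rounding]
A \emph{snap rounding of $S$ with error $r$} is a complex $Q$ with vertices in $\Z^d$, together with a continuous motion $\Phi_t:\bigcup S\to\R^d$, $t\in[0,1]$, starting at the identity, such that:
\begin{enumerate}
\item[(R1)] for each $\sigma\in S$, $\Phi_1(\sigma)=|Q(\sigma)|$ for a subcomplex $Q(\sigma)$ of dimension at most $\dim\sigma$, and $Q$ is the union of these subcomplexes;
\item[(R2)] if $\Phi_t(x)=\Phi_t(y)$, then $\Phi_{t'}(x)=\Phi_{t'}(y)$ for all $t'\ge t$;
\item[(R3)] for all $\sigma\in S$ and all $t$, the $L_\infty$ Hausdorff distance between $\sigma$ and $\Phi_t(\sigma)$ is at most $r$.
\end{enumerate}
\end{defn}

An algorithm has to output $Q$ and the subcomplexes $Q(\sigma)$. Note that (R3) allows a point to slide along a face. Simple examples limit what can be achieved.

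\begin{obs}\label{obs:lower}
In the worst case, (i) the error is at least $1/2$; (ii) constant error requires size $\Omega(n^d)$; and (iii) for pairwise disjoint triangles in $\R^3$, error $r<1$ requires the sizes of the $Q(\sigma)$ to sum to $\Omega(n^3)$.
\end{obs}

\begin{proof}
For (i), take a vertex with half-integer coordinates.

For (ii), take $\Omega(n)$ large simplices perpendicular to each axis, at spacing $3r$, forming a grid. The images of the $d$ simplices through a grid point $p$ have a common point, and hence a common vertex. This vertex is within distance $r$ of $p$, so different grid points give different vertices.

For (iii), put the triangles in different horizontal planes with $|x_3|<1-r$. All their images then lie in the plane $x_3=0$. Let two thirds of the triangles contribute long edges that, seen from above, form a widely spaced grid. The images of two edges that cross in this view must intersect, which gives $\Omega(n^2)$ vertices. Let each remaining triangle cover the grid in this view with a wide margin. Its projected boundary winds around all these vertices throughout the motion, so its image contains them.
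\end{proof}

\subsection{Related Work}

Greene and Yao~\cite{GY} showed how to round segments in the plane consistently. Planar snap rounding, in which segments are routed through the centers of the pixels that contain vertices, was developed by Greene and by Hobby~\cite{Hobby}. Guibas and Marimont~\cite{GM} described it as a continuous motion. Goodrich et al.~\cite{GGHT} proposed a scheme for segments in space, and Milenkovic~\cite{Milenkovic} sketched one for polyhedral subdivisions, but rounded edges can cross in these schemes (see~\cite{DLL20,Fortune}).

Fortune~\cite{Fortune} rounds a subdivision of $\R^3$ by projecting it to a plane and lifting a triangulation of the projection. He obtains $O(n^4)$ vertices and error $3/2$, but his coordinates are multiples of $2^{-\lceil\log_2n+2\rceil}$, so the error bound is $\Theta(n)$ grid units. Devillers et al.\ obtained integer coordinates, first with size $O(n^{15})$ and time $O(n^{19})$~\cite{DLL18}, and later with size $O(n^{13})$ and time $O(n^{15})$~\cite{DLL20}. They also give smaller bounds under assumptions on the input. For a practical approach without such worst-case guarantees, see Milenkovic and Sacks~\cite{MS}.

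Our first algorithm uses projection and lifting, as these papers do. Our second algorithm borrows tools from optimization and meshing: a local norm related to Dikin's ellipsoids~\cite{Dikin}, anisotropic Voronoi diagrams~\cite{LS}, weights that remove near-degeneracies~\cite{CDEFT}, and the use of the Local Lemma to find a good perturbation~\cite{BDG}. Steiner points in geometric progression are due to Aleksandrov et al.~\cite{ALMS}, and were combined with common slices in~\cite{Ahmed}.

\subsection{Pushing Faces onto Subcomplexes}\label{sec:push}

Let $C=[-1,1]^d$. For each $\sigma\in S$ and each outer facet normal $a$ of $\sigma+C$, scaled so that $\|a\|_1=1$, form the affine function $h(y)=a\cdot y-\max_{x\in\sigma}a\cdot x$. These functions are nonpositive on $\sigma$. The facet normals of $\sigma+rC$ are the same for all $r>0$, so $\sigma+rC$ is exactly the set where all these functions are at most $r$.

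Let $H_S$ consist of these functions for all $\sigma$, the $d$ coordinate functions, and, for each $\sigma$, one affine function $h_\sigma$ that vanishes on $\sigma$ and has $\|\nabla h_\sigma\|_1=1$. Then $H_S$ has $O(n)$ members, and each vanishes somewhere in $D$. Both algorithms construct the following object for $H_S$.

\begin{defn}[Snap Map]
Let $H$ be a finite set of affine functions. An \emph{$r$-snap map} for $H$ is a complex $T$ with integer vertices and a locally Lipschitz map $\varphi$ from $D$ or $\R^d$ to $|T|$, such that:
\begin{enumerate}
\item[(S1)] $x\mapsto(1-t)x+t\varphi(x)$ is injective for every $t\in[0,1)$;
\item[(S2)] if $h\in H$ and $h(x)\le0$, then $h(v)\le r\|\nabla h\|_1$ for every vertex $v$ of the carrier of $\varphi(x)$.
\end{enumerate}
\end{defn}

The image $\varphi(\sigma)$ may cover only part of a simplex. We repair this with radial projections in the manner of Federer and Fleming~\cite{FF}. A \emph{piece} is a semialgebraic set of constant description complexity contained in one simplex of $T$.

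\begin{lem}\label{lem:push}
An $r$-snap map $(T,\varphi)$ for $H_S$ yields a snap rounding of $S$ with error $r$ and $Q\subseteq T$. If each $\varphi(\sigma)$ is given as a union of pieces, the rounding can be computed in time linear in the size of $T$ plus the number of pieces.
\end{lem}

\begin{proof}
First move each $x$ to $\varphi(x)$ as in (S1). Then process the simplices $\tau\in T$ of positive dimension, in order of nonincreasing dimension. Write $Y_\sigma$ for the current image of $\sigma$. We maintain the invariant that each $Y_\sigma$ either contains a processed simplex or misses its relative interior.

The sets $Y_\sigma\cap\tau$ are closed, so their boundaries in $\tau$ are nowhere dense. Hence there are a point $p$ in the relative interior of $\tau$ and an $\eta\in(0,1)$ such that each $Y_\sigma$ either contains or misses $p+\eta(\tau-p)$. For $b\in\partial\tau$ and $s\in[0,1]$, move $p+s(b-p)$ at constant speed to $p+\min(1,s/\eta)(b-p)$. This fixes $\partial\tau$. In a larger simplex containing $\tau$, write a point as $(1-\lambda)x+\lambda y$ with $x\in\tau$ and $y$ in the opposite face, and let $x$ move as above. Simplices not containing $\tau$ stay fixed. This step is Lipschitz on each simplex, maps each simplex onto itself, and is injective until its last moment.

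If $Y_\sigma$ contains $\tau$, the invariant shows that the step maps $Y_\sigma$ onto itself. Otherwise $Y_\sigma$ misses the relative interior of every larger simplex containing $\tau$. Then only $Y_\sigma\cap\tau$ changes, and it becomes either $\tau$ or a subset of $\partial\tau$. So the invariant is maintained, and at the end each $Y_\sigma$ is the union of a subcomplex. Lipschitz maps do not increase Hausdorff dimension, which gives (R1). Each stage acts on current positions and is injective until its last moment, which gives (R2).

If $x\in\sigma$, then by (S2) the carrier of $\varphi(x)$ lies in the convex set $\sigma+rC$. The point $x$ moves straight to this carrier and never leaves it, so $\Phi_t(\sigma)\subseteq\sigma+rC$. For the other half of (R3), fix $t$ and $r'>r$. For each $x\in\sigma$, the inclusion just proved gives a point $y_x$ in the smallest face of $\sigma$ containing $x$, with $\|y_x-\Phi_t(x)\|_\infty\le r$. Choose an open neighborhood of $x$ in $\sigma$ that meets only faces containing $x$, and on which $\|y_x-\Phi_t(\cdot)\|_\infty<r'$. Averaging the points $y_x$ by a partition of unity subordinate to these neighborhoods gives a continuous map $\psi:\sigma\to\sigma$ with $\|\psi-\Phi_t\|_\infty<r'$. It maps every face of $\sigma$ into itself, so it has degree one and is onto. Thus every point of $\sigma$ is within $r'$ of $\Phi_t(\sigma)$, and (R3) follows.

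A piece is moved only when a face of its simplex is processed. It therefore takes part in $O(1)$ steps and keeps constant complexity. To process $\tau$, take the polynomials that describe the intersections of the pieces with $\tau$, and discard those that vanish identically on $\tau$. Choose $p$, one coordinate at a time, so that none of the others vanishes at $p$, and choose $\eta$ so that none vanishes on $p+\eta(\tau-p)$. This takes time linear in their number. Finally, $Q(\sigma)$ consists of the simplices whose relative interiors meet a final piece of $\sigma$.
\end{proof}

\subsection{Placing the Steiner Points}

The vertices of $T$ are our Steiner points. Suppose that the projection of the input to $\R^{d-1}$ has been rounded, and that Steiner points are put on the vertical line over each rounded vertex. Faces that were separated horizontally may now lie over the same edge, and if each face picks its own Steiner points, their images can cross. As in~\cite{Ahmed}, the remedy is to order the Steiner points on all vertical lines by one common function, whose level sets we call \emph{slices}. Horizontal slices turn a slanted face into a staircase whose size grows with $N$. Our first algorithm lets a slice follow the input hyperplanes, and the least steep hyperplane takes precedence when they disagree. A steep hyperplane can afford to give way, because a large vertical deviation from it is only a small distance.

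Each projection, however, squares the number of hyperplanes and may double the error. Our second algorithm does not project. It uses slices parallel to every input hyperplane, at distances in geometric progression, and lets all of them together determine the density of the Steiner points.

\section{Rounding using Slices Ordered by Steepness}\label{sec:first}

Let $H$ be any set of $m$ affine functions on $\R^d$, and let $r_d=2^{d-3}$. We construct an $r_d$-snap map for $H$, defined on all of $\R^d$, by recursion on $d$.

\subsection{Algorithm}

Write $x=(x',x_d)$, and assume that $H$ contains the function $x_d$. Let $H_0$ be the set of functions of $H$ that do not depend on $x_d$. The others vanish on the graphs of distinct affine functions $g_1,\dots,g_\ell$ of $x'$. We number them so that their \emph{steepnesses} $\gamma_j=\|\nabla g_j\|_1$ are nondecreasing.

\subsubsection{Slicing Phase}

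This phase produces a snap map $(T',\varphi')$ on $\R^{d-1}$, a locally Lipschitz function $U:\R^d\to\R$ that is nondecreasing in $x_d$, and integers $k_j^-(v),k_j^+(v)$ for each vertex $v$ of $T'$ and each $j$. We write $\mu_v(x')$ for the barycentric coordinate of $\varphi'(x')$ at $v$.

\paragraph{The case $d\ge3$.}
Let $(T',\varphi')$ be an $r_{d-1}$-snap map for
\[
H'=H_0\cup\{g_i-g_j-\tfrac18: i\ne j\}.
\]
With $\kappa(s)=\max(-1,\min(1,8s))$, put
\begin{gather*}
U(x)=\sum_{j=1}^\ell4^{-j}\kappa\bigl(x_d-g_j(x')\bigr),\\
k_j^+(v)=\lfloor g_j(v)+r_d\gamma_j+\tfrac34\rfloor,\qquad
k_j^-(v)=\lceil g_j(v)-r_d\gamma_j-\tfrac34\rceil .
\end{gather*}

\paragraph{The case $d=2$.}
The \emph{critical} abscissae are $0$, those where two of the lines $g_j$ cross, and the zeros of the nonconstant functions in $H_0$. An integer is \emph{hot} if it is at distance at most $1/2$ from a critical abscissa. A \emph{gap} is a connected component of the union of the intervals $[k-\frac12,k+\frac12]$ over the integers $k$ that are not hot. No gap contains a critical abscissa. Let $T'$ be the path through the hot integers, and put
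\[
k_j^+(v)=\lfloor g_j(v)+\tfrac12(\gamma_j+1)\rfloor,\qquad
k_j^-(v)=\lceil g_j(v)-\tfrac12(\gamma_j+1)\rceil .
\]
Choose $\eta\in(0,\frac12)$ so small that no critical abscissa has distance in $(0,\eta]$ from $\Z+\frac12$, and that for all $j$ and all hot $v$,
\begin{equation}\label{eq:eta}
k_j^-(v)-\tfrac12<g_j(v)-\gamma_j(\tfrac12+\eta)
\quad\text{and}\quad
g_j(v)+\gamma_j(\tfrac12+\eta)<k_j^+(v)+\tfrac12 .
\end{equation}
This is possible because \eqref{eq:eta} holds for $\eta=0$. The map $\varphi'$ rises linearly from a hot integer $v$ to the next one over the gap between them, or over $[v+\frac12-\eta,v+\frac12+\eta]$ if the next one is $v+1$. Elsewhere it is locally constant.

Outside the gaps, slices are horizontal. Over a gap the lines $g_j$ are disjoint, and a slice is a fixed convex combination of two consecutive lines, a translate of the top line upward, or a translate of the bottom line downward. These parts join into disjoint $x_1$-monotone curves that cover the plane. Let $U(x)$ be the height at which the curve through $x$ meets the line $x_1=0$.

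\subsubsection{Lifting Phase}

The Steiner points over a vertex $v$ of $T'$ are the points $(v,k)$ with $k\in K_v=\{k_j^-(v),k_j^+(v):1\le j\le\ell\}$. Let $\omega>0$ be the margin given by Lemma~\ref{lem:slices} below. For each $v$ and each $k\in K_v$ except the largest, choose a closed interval $I_{v,k}$ of positive length, all of whose points are at distance less than $\omega$ from $U(v,k+\frac12)$. Choose all these intervals pairwise disjoint, with those of any one $v$ in order of increasing $k$. This can be done because $U$ is nondecreasing in $x_d$.

Let $\zeta_v:\R\to\R$ be the continuous function that rises linearly on $I_{v,k}$ from $k$ to its successor in $K_v$, and is elsewhere locally constant with values in $K_v$. If $u$ is interior to $I_{v,k}$, let $E_v(u)$ consist of $(v,k)$ and the next Steiner point above it. Otherwise let $E_v(u)=\{(v,\zeta_v(u))\}$. The simplices of $T$ are spanned by the subsets of $\bigcup_{v}E_v(u)$, where $u\in\R$ and $v$ runs over the vertices of one simplex of $T'$. Finally, put
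\[
\varphi(x)=\sum_v\mu_v(x')\,\bigl(v,\zeta_v(U(x))\bigr).
\]

\subsection{Correctness and Analysis}

The map $\varphi$ is locally Lipschitz by construction. We first show that the use of a common function $U$ rules out crossings, and then bound the error.

\begin{lem}\label{lem:complex1}
$T$ is a complex, and $\varphi$ satisfies (S1).
\end{lem}

\begin{proof}
Consider a convex combination supported on one of the sets $\bigcup_vE_v(u)$, and let $(p,z)$ be the resulting point. The total weight $\alpha_v$ over $v$ is the barycentric coordinate of $p$ in $T'$, so it is determined by $p$. Since the intervals are disjoint, at most one $E_v(u)$ has two points, and all other functions $\zeta_{w}$ are constant on the corresponding interval. After moving $u$ within that interval, we may therefore assume that for each $v$ the weight $\alpha_v$ lies on one Steiner point or two consecutive ones, with mean height $\zeta_v(u)$. The combination is then determined by the values $\zeta_v(u)$ with $\alpha_v>0$. These values are determined by $z=\sum_v\alpha_v\zeta_v(u)$, because all $\zeta_v$ are nondecreasing. So the combination is unique, and $T$ is a complex.

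Suppose that $x$ and $y$ have the same image at a time $t<1$. Then $x'=y'$ by (S1) for $\varphi'$, which for $d=2$ holds because $\varphi'$ is nondecreasing. On a vertical line, the last coordinate of $(1-t)x+t\varphi(x)$ is strictly increasing in $x_d$. Hence $x=y$.
\end{proof}

\begin{lem}\label{lem:slices}
There is an $\omega>0$ such that, for all $j$ and whenever $\mu_v(x')>0$,
\begin{align*}
x_d\le g_j(x')&\ \Longrightarrow\ U(x)\le U(v,k_j^+(v)+\tfrac12)-\omega,\\
x_d\ge g_j(x')&\ \Longrightarrow\ U(x)\ge U(v,k_j^-(v)-\tfrac12)+\omega.
\end{align*}
\end{lem}

\begin{proof}
The two statements are mirror images, so we prove the first. Let $y=(v,k_j^+(v)+\frac12)$.

\emph{Case 1: $d=2$.} Follow the slice through $x$ to the abscissa $v$. If $x$ is over a gap, this gap ends at $v\pm\frac12$, and the slice stays on or below $g_j$ up to that end. The rest of the way is horizontal and starts at an abscissa within $\frac12+\eta$ of $v$. So the slice arrives at height at most $g_j(v)+\gamma_j(\frac12+\eta)$, which is less than $y_2$ by~\eqref{eq:eta}. Since $U$ is strictly increasing in $x_2$, this gives a positive margin for each of the finitely many pairs $(v,j)$. Let $\omega$ be the smallest margin.

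\emph{Case 2: $d\ge3$.} Here $y_d>g_j(v)+r_d\gamma_j+\frac14$. We compare $U(x)$ and $U(y)$ term by term. Let $i<j$, and suppose that $\kappa(x_d-g_i(x'))>-1$. Then $g_i(x')-\frac18<x_d\le g_j(x')$. Applying (S2) to the function $g_i-g_j-\frac18$ of $H'$, and using $\gamma_i\le\gamma_j$, we get
\[
g_i(v)\le g_j(v)+\tfrac18+r_{d-1}(\gamma_i+\gamma_j)
\le g_j(v)+\tfrac18+r_d\gamma_j<y_d-\tfrac18 .
\]
So $\kappa(y_d-g_i(v))=1$. Thus no term with $i<j$ is larger at $x$ than at $y$. The $j$th term is at most $0$ at $x$ and equals $4^{-j}$ at $y$. Therefore
\[
U(y)-U(x)\ge4^{-j}-2\sum_{i>j}4^{-i}\ge\tfrac13\,4^{-j},
\]
and we can take $\omega=\frac13\,4^{-\ell}$.
\end{proof}

\begin{lem}\label{lem:error1}
The map $\varphi$ satisfies (S2) with $r=r_d$.
\end{lem}

\begin{proof}
Let $(v,k)$ be a vertex of the carrier of $\varphi(x)$. Then $\mu_v(x')>0$ and $(v,k)\in E_v(U(x))$.

For functions in $H_0$ the claim follows from the recursion if $d\ge3$, and is trivial if the function is constant. For $d=2$ it suffices, by symmetry, to show that $v\le z+\frac12$ for each critical abscissa $z\ge x_1$. This is clear if $v$ is the smallest hot integer. Otherwise $x_1>v-\frac12-\eta$, or $x_1$ lies in a gap ending at $v-\frac12$. As $z$ lies neither in a gap nor in $(v-\frac12-\eta,v-\frac12)$, we get $z\ge v-\frac12$.

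Every other function in $H$ is a positive multiple of some $\pm(x_d-g_j(x'))$, whose gradient has $L_1$ norm $1+\gamma_j$. Suppose that $x_d\le g_j(x')$. Either $k_j^+(v)$ is the largest element of $K_v$, or Lemma~\ref{lem:slices} puts $U(x)$ to the left of $I_{v,k_j^+(v)}$. In both cases
\[
k\le k_j^+(v)\le g_j(v)+r_d(1+\gamma_j),
\]
where we use $r_2=\frac12$ and $r_d\ge1$ for $d\ge3$. Now suppose that $x_d\ge g_j(x')$. If $k_j^-(v)$ has a predecessor $k'$ in $K_v$, then $k'+\frac12\le k_j^-(v)-\frac12$, so Lemma~\ref{lem:slices} puts $U(x)$ to the right of $I_{v,k'}$. Hence $k\ge k_j^-(v)\ge g_j(v)-r_d(1+\gamma_j)$.
\end{proof}

\begin{thm}\label{thm:first}
For every fixed $d\ge2$, a snap rounding of $S$ with error $2^{d-3}$ and size $O(n^{2^d-1})$ can be computed in time polynomial in $n$. For $d=3$ the error is $1$, the size is $O(n^7)$, and the time is $O(n^{10}\log n)$.
\end{thm}

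\begin{proof}
By Lemmas~\ref{lem:complex1} and~\ref{lem:error1}, $(T,\varphi)$ is an $r_d$-snap map. Each simplex of $T'$ has $O(m)$ intervals at its vertices, so it gives $O(m)$ simplices of $T$. For $d=2$ there are $O(m^2)$ hot integers, so $T$ has size $O(m^3)$. For $d\ge3$ the set $H'$ has $O(m^2)$ members, so by induction $T$ has size $O(m\cdot m^{2(2^{d-1}-1)})=O(m^{2^d-1})$. We take $H=H_S$ and apply Lemma~\ref{lem:push}. It remains to compute the pieces.

For $d=2$, choose the intervals $I_{v,k}$ to avoid the $O(m^3)$ values that $U$ takes on the lines $g_j$ over the gaps. For $u$ in one such interval, the height of the slice $U=u$ at any fixed abscissa is then affine in $u$. Cut the plane into $O(m^2)$ vertical strips at the ends of the gaps and the breakpoints of $\varphi'$. In each strip at most two of the $\mu_v$ are nonzero; cut the strip along the slices at the ends of their intervals. We obtain $O(m^3)$ trapezoids, on each of which $\varphi$ is a rational map of bounded degree into one simplex. All of this requires tracing $O(m^3)$ slices through $O(m^2)$ gaps, which takes $O(m^5\log m)$ time by binary search.

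For $d\ge3$, cut the prism over each cell from the recursion by the hyperplanes $x_d=g_j(x')\pm\frac18$, and triangulate within $D$. Then $U$ is affine on each part. Cut each part again where $U$ equals an end of one of the $O(m)$ relevant intervals. This gives polynomially many polytopes of constant complexity, on each of which $\varphi$ is a rational map of bounded degree into one simplex. For $d=3$ we do this only within each $\sigma\in S$. Over each of the $O(n^6)$ trapezoids, $\sigma$ is cut into $O(n^2)\cdot O(n)$ parts, so there are $O(n^{10})$ pieces in all. The planar step has $O(n^2)$ lines and takes $O(n^{10}\log n)$ time. Evaluating $U$ for the $O(n^7)$ Steiner points and sorting the values takes $O(n^8)$ time.
\end{proof}

\section{Rounding using Slices in Geometric Progression}\label{sec:second}

Now let $H=H_S$, and write $a_h=\nabla h$, so that $\|a_h\|_1=1$. Imagine slicing space parallel to each hyperplane $h=0$, with spacing
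\[
s_h(x)=\delta+\delta^2|h(x)|
\]
near the point $x$, for a small constant $\delta$. Each hyperplane contributes $O(\log N)$ slices. We do not construct their arrangement. Instead we use a norm that measures how many slices a vector crosses, capped by the Euclidean norm because the grid cannot resolve anything finer:
\[
B_x=\sum_{h\in H}\frac{a_ha_h^{\top}}{s_h(x)^2},\qquad
G_x=(I+B_x^{-1})^{-1},\qquad
\|u\|_x^2=u^{\top}G_xu .
\]
The matrix $B_x$ is positive definite because $H$ contains the coordinate functions. In the positive semidefinite order, $G_x\preceq I$ and $G_x\preceq B_x$.

\subsection{Algorithm}

Given $\epsilon\in(0,\frac12]$, let $\xi$ be $\epsilon$ times a sufficiently small positive constant depending on $d$. Put
\[
\beta=\xi^{8d^2},\qquad\delta=\beta^2,\qquad\rho=d+2,\qquad D'=30\rho D .
\]

\subsubsection{Sampling Phase}

We build a set $V\subset\Z^d$ of Steiner points from a queue that initially holds the origin. A point $z$ taken from the queue is added to $V$ if $z\in D'$ and $\|z-w\|_w>\xi$ for all $w$ already in $V$. When a point $v$ is added, its \emph{successors} join the queue. They are the $2d$ points $v\pm e_i$, and a nearest grid point to $v+u$ for each $u$ in a set of $O(1)$ vectors. This set is chosen to come within $\|\cdot\|_v$-distance $1$ of every vector of $\|\cdot\|_v$-length at most $\rho$. When the queue is empty,
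\begin{equation}\label{eq:succ}
\text{every successor }z\in D'\text{ has some }w\in V\text{ with }\|z-w\|_w\le\xi .
\end{equation}

\subsubsection{Weighting Phase}

Each $v\in V$ receives a weight $\theta_v\in[0,\xi]$, which defines its \emph{power function}
\[
\pi_v(x)=\tfrac12\|x-v\|_v^2+\theta_v .
\]
A \emph{conflict} is a triple $(o,A,A')$ such that $A,A'\subset V$ are disjoint nonempty sets of at most $d+1$ points each, $o\in A$, all points of $A\cup A'$ are within $\|\cdot\|_o$-distance $5(\rho+1)$ of $o$, and the convex hulls of $A$ and $A'$ are within $\|\cdot\|_o$-distance $\beta$ of each other. For each conflict we fix coefficients $c_v$ that are nonnegative with sum $1$ on $A$, nonpositive with sum $-1$ on $A'$, and satisfy $\|\sum_vc_vv\|_o\le\beta$. They do not depend on the weights. We require
\begin{equation}\label{eq:generic}
\Bigl|\sum_vc_v\pi_v(o)\Bigr|>\sqrt\beta\qquad\text{for every conflict.}
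\end{equation}
We draw the weights independently and uniformly. While some conflict violates~\eqref{eq:generic}, we redraw the weights of its points.

For $x\in D$, let $\mu(x)$ be the probability vector on $V$ that minimizes $\sum_v\bigl(\mu_v\pi_v(x)+\frac\beta2\mu_v^2\bigr)$. Call $v$ \emph{active} at $x$ if $\mu_v(x)>0$. The simplices of $T$ are spanned by the sets of Steiner points that are active at a common point, and
\[
\varphi(x)=\sum_v\mu_v(x)\,v .
\]

\subsection{Correctness and Analysis}

In the lemmas of this section, constants in $O(\cdot)$ depend on $d$ only. We begin with the properties of the norm.

\begin{lem}\label{lem:norm}
For all $h\in H$ and $x,y,u\in\R^d$:
\begin{enumerate}
\item[(i)] $|a_h\cdot u-a_h\cdot G_xu|\le s_h(x)\|u\|_x$;
\item[(ii)] $|a_h\cdot u|\le(1+s_h(x))\|u\|_x$;
\item[(iii)] if $\lambda=2\delta\|y-x\|_x<1$, then $(1+\lambda)^{-2}G_x\preceq G_y\preceq(1-\lambda)^{-2}G_x$.
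\end{enumerate}
\end{lem}

\begin{proof}
An eigenvector of $B_x$ with eigenvalue $b$ is an eigenvector of $(I-G_x)G_x^{-1}(I-G_x)$ with eigenvalue $\frac1{b(1+b)}\le\frac1b$. Moreover, $a_ha_h^{\top}\preceq s_h(x)^2B_x$ implies $a_h^{\top}B_x^{-1}a_h\le s_h(x)^2$. Part (i) now follows from the Cauchy--Schwarz inequality. Part (ii) follows from (i), since $|a_h\cdot G_xu|\le\|a_h\|_x\|u\|_x\le\|u\|_x$.

By (ii) and $\delta\le s_h(x)$,
\[
|s_h(y)-s_h(x)|\le\delta^2(1+s_h(x))\|y-x\|_x\le\lambda s_h(x).
\]
Hence $(1-\lambda)^2B_x^{-1}\preceq B_y^{-1}\preceq(1+\lambda)^2B_x^{-1}$. The same inequalities then hold for $I+B_x^{-1}$ and $I+B_y^{-1}$, and inverting gives (iii).
\end{proof}

We say that $x$ and $y$ are \emph{close} if $\|y-x\|_x=O(1)$. By (iii), the norms at close points agree up to a factor $1+O(\delta)$, and $|u^{\top}(G_x-G_y)u'|=O(\delta)\|u\|_x\|u'\|_x$. In particular, closeness is symmetric and passes along chains of bounded length. If $o$, $x$, $y$ and a point $v\in V$ are all close, then
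\begin{equation}\label{eq:diff}
\pi_v(x)-\pi_v(y)=(x-y)^{\top}G_v\Bigl(\frac{x+y}2-v\Bigr)
=(x-y)^{\top}G_o\Bigl(\frac{x+y}2-v\Bigr)+O(\delta)\|x-y\|_o .
\end{equation}
Applying (ii) to the coordinate functions shows that $y\in D'$ whenever $x\in D$ and $\|y-x\|_x\le10\rho$.

The vector $\mu(x)$ is the Euclidean projection of $(-\pi_v(x)/\beta)_{v\in V}$ onto the probability simplex. Projections onto convex sets are Lipschitz and monotone. So $\varphi$ is Lipschitz on $D$, and
\begin{equation}\label{eq:mono}
\sum_v\bigl(\mu_v(x)-\mu_v(y)\bigr)\bigl(\pi_v(x)-\pi_v(y)\bigr)\le0 .
\end{equation}
Moving mass away from an active point cannot decrease the objective, so
\begin{equation}\label{eq:active}
\pi_v(x)\le\min_{w\in V}\pi_w(x)+\beta\qquad\text{if $v$ is active at $x$.}
\end{equation}

\begin{lem}\label{lem:cover}
If $v$ is active at $x\in D$, then $\|x-v\|_v\le\rho+1$.
\end{lem}

\begin{proof}
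Let $Z$ be the set of $x\in D$ such that $\|x-v\|_v\le\rho$ for some $v\in V$. It is closed and contains the origin. For such $x$ and $v$, some successor $z$ of $v$ has $\|x-z\|_v\le1+\sqrt d/2$, because $G_v\preceq I$. Then $z\in D'$, and \eqref{eq:succ} gives $w\in V$ with
\[
\|x-w\|_w\le(1+O(\delta))(1+\sqrt d/2)+\xi<\rho .
\]
So $Z$ is also open in $D$, and $Z=D$. By~\eqref{eq:active}, an active point $v$ therefore has $\|x-v\|_v^2\le\rho^2+2\xi+2\beta\le(\rho+1)^2$.
\end{proof}

\begin{lem}\label{lem:count}
Let $L=n\delta^{-2}\log N$. The set $V$ has $O(\xi^{-d}L^d)$ points. Of these, $O(\xi^{-d})$ are close to any given point, and for each $h\in H$, $O(\xi^{-d}L^{d-1})$ satisfy $|h(v)|\le1$.
\end{lem}

\begin{proof}
Let $\nu$ be the measure with density $\sqrt{\det G_x}$. By Lemma~\ref{lem:norm}(iii) and the rule for adding points, the ellipsoids $\{y:\|y-v\|_v\le\xi/3\}$, $v\in V$, are pairwise disjoint and have measure $\Omega(\xi^d)$ each. The points close to a given point lie in a set of measure $O(1)$, which proves the second claim. By Lemma~\ref{lem:norm}(ii), all the ellipsoids lie in $2D'$, and those with $|h(v)|\le1$ lie in the slab $|h|\le2$. It remains to measure these two regions.

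Let $P$ be a flat of dimension $k$, and let $|_P$ denote restriction to its directions, in orthonormal coordinates. By the Cauchy--Binet formula and the subadditivity of the square root,
\[
\sqrt{\det(G_x|_P)}\le\sqrt{\det(B_x|_P)}
\le\sum_{J}\bigl|\det(a_f|_P)_{f\in J}\bigr|\prod_{f\in J}\frac1{s_f(x)},
\]
where $J$ runs over the $k$-element subsets of $H$. To integrate a nonzero term, use the functions $f\in J$ as coordinates on $P$. The Jacobian cancels the determinant, and $|f|=O(N)$ on $2D'$. Hence
\[
\int_{P\cap2D'}\sqrt{\det(G_x|_P)}\,dx
\le O(n^k)\Bigl(\int_{|z|\le O(N)}\frac{dz}{\delta+\delta^2|z|}\Bigr)^k=O(L^k).
\]
Taking $P=\R^d$ gives $\nu(2D')=O(L^d)$. If $P$ is a hyperplane with unit normal $e$, Fischer's inequality gives $\det G_x\le(e^{\top}G_xe)\det(G_x|_P)\le\det(G_x|_P)$. The slab $|h|\le2$ has Euclidean width $O(1)$. Integrating over the hyperplanes contained in it shows that its part in $2D'$ has measure $O(L^{d-1})$.
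\end{proof}

\begin{lem}\label{lem:weights}
The weighting phase achieves~\eqref{eq:generic} after an expected $O(1)$ redrawings per conflict.
\end{lem}

\begin{proof}
We use the following theorem of Moser and Tardos~\cite{MT}. Suppose that finitely many bad events are determined by independent random variables, that each has probability at most $p$ and shares variables with at most $q\ge1$ others, and that $\mathrm{e}p(q+1)\le1$. Then repeatedly redrawing the variables of a bad event that occurs eliminates all bad events, after an expected number of at most $1/q$ redrawings per event.

Each conflict has a coefficient $c_v\ge1/(d+1)$. Conditioning on the other weights shows that it violates~\eqref{eq:generic} with probability $O(\sqrt\beta/\xi)=O(\xi^{4d^2-1})$. By Lemma~\ref{lem:count} it shares a point with $O(\xi^{-d(2d+1)})$ conflicts. The product of these two bounds is $O(\xi)$, so the theorem applies.
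\end{proof}

The next lemma says that the simplices of $T$ do not cross, and do not even come near to crossing.

\begin{lem}\label{lem:separate}
Let $\alpha$ and $\alpha'$ be probability vectors supported on the points active at $x$ and at $y$, respectively. Then
\[
\Bigl\|\sum_v(\alpha_v-\alpha'_v)v\Bigr\|_x\ge\frac\beta4\,\|\alpha-\alpha'\|_1 .
\]
\end{lem}

\begin{proof}
Suppose not. The positive and negative parts of $\alpha-\alpha'$ each have mass $\frac12\|\alpha-\alpha'\|_1>0$. Normalizing them gives disjoint sets $A$ and $A'$, active at $x$ and at $y$ respectively, and points $p$ and $p'$ in their convex hulls with $\|p-p'\|_x<\beta/2$. By Carath\'eodory's theorem we may assume that each set has at most $d+1$ points. Pick $o\in A$. By Lemma~\ref{lem:cover}, $x$ is close to $p$ and to all points of $A$, and $y$ is close to $p'$ and to all points of $A'$. So all these points are close to one another, and $\|p-p'\|_o\le\beta$. For $v\in A'$, the chain $o,x,p,p',y,v$ gives
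\[
\|v-o\|_o\le4(\rho+1)(1+O(\delta))+\beta\le5(\rho+1).
\]
For $v\in A$, the chain $o,x,v$ gives the same bound. Thus $(o,A,A')$ is a conflict.

Let $F=\sum_vc_v\pi_v$, with the coefficients of this conflict. Since $A$ is active at $x$, \eqref{eq:active} gives $F(x)\le\beta$. Since $A'$ is active at $y$, it gives $F(y)\ge-\beta$. By~\eqref{eq:diff} and $\sum_vc_v=0$,
\[
F(x)-F(o)=-(x-o)^{\top}G_o\sum_vc_vv+O(\delta)=O(\beta),
\]
and likewise $F(y)-F(o)=O(\beta)$. Hence $|F(o)|=O(\beta)$, contradicting~\eqref{eq:generic}.
\end{proof}

\begin{lem}\label{lem:complex2}
$T$ is a complex, and $\varphi$ satisfies (S1).
\end{lem}

\begin{proof}
By Lemma~\ref{lem:separate}, different convex combinations supported on simplices of $T$ give different points. So $T$ is a complex.

Suppose that $(1-t)x+t\varphi(x)=(1-t)y+t\varphi(y)$ with $x\ne y$ and $0<t<1$. By Lemma~\ref{lem:cover} this point is close to both $x$ and $y$. So $x$, $y$ and the points active at either of them are all close. The vector $\varphi(x)-\varphi(y)$ is a negative multiple of $x-y$, and in particular $\Delta=\mu(x)-\mu(y)\ne0$. Using~\eqref{eq:diff} with $o=x$, then $\sum_v\Delta_v=0$, and then Lemma~\ref{lem:separate}, we obtain
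\begin{align*}
\sum_v\Delta_v\bigl(\pi_v(x)-\pi_v(y)\bigr)
&\ge-(x-y)^{\top}G_x\bigl(\varphi(x)-\varphi(y)\bigr)-O(\delta)\|x-y\|_x\|\Delta\|_1\\
&=\|x-y\|_x\bigl(\|\varphi(x)-\varphi(y)\|_x-O(\delta)\|\Delta\|_1\bigr)\\
&\ge\|x-y\|_x\|\Delta\|_1\bigl(\beta/4-O(\delta)\bigr).
\end{align*}
This is positive because $\delta=\beta^2$, which contradicts~\eqref{eq:mono}.
\end{proof}

Although the norms $\|\cdot\|_x$ are Euclidean, the error is nearly optimal in the $L_\infty$ metric. The reason is that an active point has to compete with its $2d$ neighbors in the grid.

\begin{lem}\label{lem:error2}
The map $\varphi$ satisfies (S2) with $r=\frac12+\epsilon$.
\end{lem}

\begin{proof}
The vertices of the carrier of $\varphi(x)$ are the points $v$ active at $x$. Let $z=v\pm e_i$. By Lemma~\ref{lem:cover} we have $z\in D'$, so \eqref{eq:succ} gives $w\in V$ with $\|z-w\|_w\le\xi$. The points $x,v,z,w$ are close, and $\pi_v(x)\le\pi_w(x)+\beta$. Therefore
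\[
\|x-v\|_x^2\le\|x-w\|_x^2+O(\xi)\le\|x-v\mp e_i\|_x^2+O(\xi).
\]
Expanding the last square gives $\pm2e_i^{\top}G_x(x-v)\le\|e_i\|_x^2+O(\xi)\le1+O(\xi)$. As this holds for both signs and all $i$,
\[
\|G_x(v-x)\|_\infty\le\tfrac12+O(\xi).
\]
If $h(x)\le0$, then Lemma~\ref{lem:norm}(i) and $\|a_h\|_1=1$ give
\begin{align*}
h(v)&\le h(x)+\|G_x(v-x)\|_\infty+s_h(x)\|v-x\|_x\\
&\le-|h(x)|+\tfrac12+O(\xi)+O(\delta+\delta^2|h(x)|)\le\tfrac12+\epsilon .\qedhere
\end{align*}
\end{proof}

\begin{thm}\label{thm:second}
For every fixed $d\ge2$ and every $\epsilon\in(0,\frac12]$, the set $S$ has a snap rounding with error $\frac12+\epsilon$ in which each $Q(\sigma)$ has size $\epsilon^{-O(1)}(n\log N)^{d-1}$. For fixed $\epsilon$, the size of $Q$ and the total size of the $Q(\sigma)$ are $O(n^d\log^{d-1}N)$, and the rounding can be computed in $O((n\log N)^{2d})$ expected time.
\end{thm}

\begin{proof}
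By Lemmas~\ref{lem:weights}, \ref{lem:complex2} and~\ref{lem:error2}, the algorithm gives a $(\frac12+\epsilon)$-snap map for $H_S$, and Lemma~\ref{lem:push} turns it into a snap rounding. Every vertex $v$ of $Q(\sigma)$ has $|h_\sigma(v)|\le1$ by (R3), so Lemma~\ref{lem:count} bounds the number of these vertices by $O(\xi^{-d}L^{d-1})$. The vertices of a simplex of $T$ are close to one another, so each vertex lies in $O(\xi^{-d^2})$ simplices. Since $1/\xi$ and $1/\delta$ are polynomial in $1/\epsilon$, the size bounds follow.

Now fix $\epsilon$, and let $M=(n\log N)^d$. The queue receives $O(M)$ points. Each matrix $G_v$ takes $O(n)$ time to compute, and each point is compared with $O(M)$ Steiner points. Another $O(M^2)$ comparisons list the $O(1)$ Steiner points close to each $v\in V$. This gives the $O(M)$ conflicts, and Lemma~\ref{lem:weights} gives the weights. By Lemma~\ref{lem:cover}, the ellipsoids $\|x-v\|_v\le\rho+1$ cover $D$, and on each of them only points close to $v$ can be active. So on each ellipsoid $\mu$ is a semialgebraic function of constant complexity. Splitting each ellipsoid according to the set of active points gives $T$. Intersecting the parts with each $\sigma$ and applying $\varphi$ gives $O(nM)$ pieces for Lemma~\ref{lem:push}. The total expected time is $O(M^2)$.
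\end{proof}

\section{Conclusion}\label{sec:conclusion}

Theorem~\ref{thm:second} matches the lower bounds of Observation~\ref{obs:lower} up to $\epsilon$ in the error and a factor $O(\log^{d-1}N)$ in the size. Neither loss occurs in the plane, and we do not know whether error $1/2$ and size $O(n^d)$ can be achieved together for $d\ge3$. Letting the spacing of the slices grow faster would remove the logarithms from Lemma~\ref{lem:count}, but the norms at close points would then no longer agree.

The constants in the second algorithm are very large, and we have not analyzed the bit complexity of either algorithm. It would be useful to have a version whose cost depends on the number of places where faces actually come near each other.

\begin{thebibliography}{99}

\bibitem{Ahmed} M.~Ahmed, S.~Das, S.~Lodha, A.~Lubiw, A.~Maheshwari and S.~Roy. Approximation algorithms for shortest descending paths in terrains. arXiv preprint, May 2008.

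\bibitem{ALMS} L.~Aleksandrov, M.~Lanthier, A.~Maheshwari and J.-R.~Sack. An $\varepsilon$-approximation algorithm for weighted shortest paths on polyhedral surfaces. In \emph{Proc.\ SWAT}, 1998.

\bibitem{BDG} J.-D.~Boissonnat, R.~Dyer and A.~Ghosh. A probabilistic approach to reducing algebraic complexity of Delaunay triangulations. In \emph{Proc.\ ESA}, 2015.

\bibitem{CDEFT} S.-W.~Cheng, T.~K.~Dey, H.~Edelsbrunner, M.~A.~Facello and S.-H.~Teng. Sliver exudation. \emph{J.~ACM} 47, 2000.

\bibitem{DLL18} O.~Devillers, S.~Lazard and W.~J.~Lenhart. 3D snap rounding. In \emph{Proc.\ SoCG}, LIPIcs 99, 30:1--30:14, 2018.

\bibitem{DLL20} O.~Devillers, S.~Lazard and W.~J.~Lenhart. Rounding meshes in 3D. \emph{Discrete Comput.\ Geom.} 64, 2020.

\bibitem{Dikin} I.~I.~Dikin. Iterative solution of problems of linear and quadratic programming. \emph{Soviet Math.\ Dokl.} 8, 1967.

\bibitem{FF} H.~Federer and W.~H.~Fleming. Normal and integral currents. \emph{Ann.\ of Math.} 72, 1960.

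\bibitem{Fortune} S.~Fortune. Vertex-rounding a three-dimensional polyhedral subdivision. \emph{Discrete Comput.\ Geom.} 22:593--618, 1999.

\bibitem{GGHT} M.~T.~Goodrich, L.~J.~Guibas, J.~Hershberger and P.~J.~Tanenbaum. Snap rounding line segments efficiently in two and three dimensions. In \emph{Proc.\ SoCG}, 284--293, 1997.

\bibitem{GY} D.~H.~Greene and F.~F.~Yao. Finite-resolution computational geometry. In \emph{Proc.\ FOCS}, 1986.

\bibitem{GM} L.~J.~Guibas and D.~H.~Marimont. Rounding arrangements dynamically. \emph{Internat.\ J.\ Comput.\ Geom.\ Appl.} 8, 1998.

\bibitem{Hobby} J.~D.~Hobby. Practical segment intersection with finite precision output. \emph{Comput.\ Geom.} 13:199--214, 1999.

\bibitem{LS} F.~Labelle and J.~R.~Shewchuk. Anisotropic Voronoi diagrams and guaranteed-quality anisotropic mesh generation. In \emph{Proc.\ SoCG}, 2003.

\bibitem{Milenkovic} V.~Milenkovic. Rounding face lattices in $d$ dimensions. In \emph{Proc.\ CCCG}, 1990.

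\bibitem{MS} V.~Milenkovic and E.~Sacks. Geometric rounding and feature separation in meshes. \emph{Computer-Aided Design} 108, 2019. arXiv:1805.03252.

\bibitem{MT} R.~A.~Moser and G.~Tardos. A constructive proof of the general Lov\'asz Local Lemma. \emph{J.~ACM} 57, 2010.

\end{thebibliography}

\end{document}
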